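\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{On sums of critical almost Mathieu spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract} \noindent The spectrum $\Sigma_\alpha$ of the critical almost Mathieu operator is a Cantor set of zero measure. Sums of $d$ such sets are the spectra of the critical almost Mathieu operators on $\Z^d$. We prove that for typical frequencies the Cantor structure is lost in high dimension. There is an absolute constant $d_0$ for which the following holds.

1) For almost every $\alpha$ and every $d\ge d_0$, the sum of $d$ copies of $\Sigma_\alpha$ is a Cantorval: it is the closure of its interior, and every endpoint of a gap is a limit of other gaps.

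2) For $d\ge d_0$ and almost every $(\alpha_1,\dots,\alpha_d)$, the set $\Sigma_{\alpha_1}+\dots+\Sigma_{\alpha_d}$ is the closure of its interior.

3) If $\alpha$ is of bounded type, the sum of sufficiently many copies of $\Sigma_\alpha$ is an interval.

The intervals in 1) and 2) come from a general criterion that applies to Cantor sets of zero thickness.
\end{abstract}

\maketitle

\section{Introduction}

Two classical tools produce intervals in sums of Cantor sets. One is thickness, through the Gap Lemma of Newhouse \cite{N} and its version for many summands due to Astels \cite{A}. The other is the theorem of Moreira and Yoccoz \cite{MY} on generic dynamically defined sets. A sum with interior may still have infinitely many gaps. Mendes and Oliveira \cite{MO} found sums of this kind and named them Cantorvals.

In spectral theory such sums are the spectra of operators with separable potentials. The basic example is the almost Mathieu operator on $\ell^2(\Z^d)$,
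\begin{equation}\label{e.H}
(Hu)(\mathbf n)=\sum_{|\mathbf m-\mathbf n|=1}u(\mathbf m)+2\lambda\sum_{j=1}^d\cos 2\pi(\theta_j+n_j\alpha_j)\,u(\mathbf n),
\end{equation}
with irrational frequencies $\alpha_j$. If $|\lambda|\neq1$, the one-dimensional spectra have positive measure, so for $d\ge2$ the spectrum has interior by Steinhaus' Theorem. Takase \cite{T} showed that it is an interval for small $\lambda$ and Diophantine frequencies, and Bourgain \cite{B} showed that gaps can occur.

We study the critical coupling $\lambda=1$. Here the spectrum is $\Sigma_{\alpha_1}+\dots+\Sigma_{\alpha_d}$, where $\Sigma_\alpha$ is the spectrum for $d=1$, and the summands are small. They have zero measure \cite{L,AK} and Hausdorff dimension at most $1/2$ \cite{BJK}. Gorodetski, Luna and Wood \cite{GLW} constructed extremely small Cantor sets whose sums are intervals. One of their motivations was the question whether the separable critical operator has Cantor spectrum or has an interval in its spectrum.

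The results we know of point to the first alternative. Answering a question of Damanik, Fillman and Gorodetski \cite{DFG}, Helffer, Liu, Qu and Zhou \cite{HLQZ} proved that in every dimension the spectrum is a Cantor set for a dense set of frequencies of positive Hausdorff dimension. For typical $\alpha$, Qu and Wang \cite{QW} recently showed that $\dim_H\Sigma_\alpha>0$. This does not imply that any sum has positive measure. We know of no earlier proof that a sum of copies of $\Sigma_\alpha$ contains an interval, for any irrational $\alpha$.

In this paper we determine the topological type of the spectrum for almost every frequency in all large dimensions. Our threshold $d_0$ is not explicit, and we do not decide whether there are intervals for small $d$, such as the case $d=2$ singled out in \cite{GLW}.

\subsection{Sums for typical frequencies}

We write $dK$ for the sum of $d$ copies of $K$. A \emph{gap} of $K$ is a component of $\R\setminus K$, bounded or not.

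\begin{defn}
A nonempty compact set $K\subset\R$ is a Cantorval if it is the closure of its interior and every endpoint of a gap is a limit of other gaps.
\end{defn}

\begin{theorem}\label{t.main}
There is $d_0$ such that for Lebesgue almost every $\alpha$ and every $d\ge d_0$, the set $d\Sigma_\alpha$ is a Cantorval.
\end{theorem}

It is asked in \cite{HLQZ} whether the spectrum of \eqref{e.H} becomes a Cantorval as $\lambda$ approaches $1$. Theorem \ref{t.main} finds Cantorvals at $\lambda=1$ itself. The word ``almost'' cannot be removed, since by \cite{HLQZ} the upper box dimension of $\Sigma_\alpha$ is less than $1/d$ for a dense set of $\alpha$.

\begin{theorem}\label{t.vector}
For $d\ge d_0$ and Lebesgue almost every $(\alpha_1,\dots,\alpha_d)$, the set $\Sigma_{\alpha_1}+\dots+\Sigma_{\alpha_d}$ is the closure of its interior.
\end{theorem}

Thus, in high dimension, the frequency vectors with Cantor spectrum form a null set.

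\subsection{Sums for frequencies of bounded type}

For frequencies such as the golden mean, all the gaps close.

\begin{theorem}\label{t.bounded}
If $\alpha$ has bounded partial quotients, then $\Sigma_\alpha$ has positive thickness, and $d\Sigma_\alpha$ is an interval for all large $d$.
\end{theorem}

\subsection{Sums of sets of zero thickness}

By Theorem \ref{t.main} and \cite{A}, a typical $\Sigma_\alpha$ has zero thickness. We replace thickness by the freedom to choose how fast to zoom into the set.

\begin{defn}
Let $\kappa\in(0,1)$, and let $(f_i,g_i)_{i\ge0}$ be pairs of nonnegative numbers. Let $K\subset\R$ be compact, with functions $\varepsilon_i:K\to(0,\infty)$ given for all large $i$. A move from $E\in K$ at step $i$ is a point $E'\in K$ with $|E'-E|\le\varepsilon_i(E)$. Its duration is $\log(\varepsilon_i(E)/\varepsilon_{i+1}(E'))$.

We call $K$ $\kappa$-steerable with data $(f_i,g_i)$ if the $\varepsilon_i$ can be chosen so that, for all large $i$ and all $E\in K$:
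\begin{itemize}
\item[(S1)] every move has duration between $\log(10/\kappa)$ and $e^{f_i}$;
\item[(S2)] some move has duration at most $f_i$;
\item[(S3)] some move has duration at least $g_i$;
\item[(S4)] some move has $|E'-E|\ge\kappa\varepsilon_i(E)$.
\end{itemize}
\end{defn}

\begin{theorem}\label{t.steer}
Fix $\kappa$ and the law of a nonnegative pair $(f,g)$ such that $f$ has a finite exponential moment and $\mathbb Eg=\infty$. There is $d_0$ with the following property. Take $d\ge d_0$ i.i.d.\ sequences with this law, either all equal or mutually independent. Then almost surely, whenever $K_1,\dots,K_d$ are $\kappa$-steerable with these sequences as data, $K_1+\dots+K_d$ is the closure of its interior.
\end{theorem}

The difficulty is that large values of $f_i$ make a summand useless over long ranges of scales, and this must not happen to all summands at once. We solve this scheduling problem with a theorem of Basu and Sly \cite{BS} from dependent percolation.

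\section{Local Structure of the Spectrum}\label{s.local}

This section collects what we need about $\Sigma=\Sigma_\alpha$ for a fixed irrational $\alpha\in(0,1)$. Subsection \ref{ss.chiral} fixes notation, and Subsection \ref{ss.bounds} bounds the transfer matrices. Subsections \ref{ss.regular} and \ref{ss.moves} turn these bounds into the properties (S1)--(S4). Subsection \ref{ss.edges} describes $\Sigma$ near an endpoint of a gap.

\subsection{The Chiral Gauge}\label{ss.chiral}

Let $\alpha=[a_1,a_2,\dots]$ have convergents $p_n/q_n$. Put $\delta_n=q_n\alpha-p_n$ and $\beta_n=|\delta_n|$, with $(q_{-1},\delta_{-1})=(0,-1)$ and $(q_0,\delta_0)=(1,\alpha)$. The signs of the $\delta_n$ alternate, and
\[
\tfrac1{2q_{n+1}}<\beta_n\le\tfrac1{q_{n+1}},\quad \beta_{n-1}=a_{n+1}\beta_n+\beta_{n+1},\quad q_{n+2}\ge2q_n,\quad \beta_n\ge2\beta_{n+2}.
\]
For real $x$, $\|x\|$ is the distance to $\Z$. We write $I(E,y)=[E-y,E+y]$ and set
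\[
\rho=2^{-1/4},\qquad h_n=\max_{1\le l\le n}\rho^{\,n-l}a_l,\qquad S_n=a_1+\dots+a_n .
\]

Let $b_k=b_k(\theta)=2\sin\pi(\theta+k\alpha)$ and $(J_\theta u)_k=b_{k-1}u_{k-1}+b_ku_{k+1}$. Becker, Jitomirskaya and Krasovsky \cite[Sections 3 and 4]{BJK} showed that $J_\theta$ has spectrum $\Sigma$ and the same density of states measure $N$ as the critical almost Mathieu operator. This measure has no atoms. The Lyapunov exponent
\[
L(z)=\int\log|z-x|\,dN(x)
\]
is nonnegative and vanishes on $\Sigma$ \cite{BJ}. Since $\int_0^1\log|b_0|\,d\theta=0$, the Thouless formula shows that $L$ is also the Lyapunov exponent of the products
\[
A_k(\theta,z)=\begin{pmatrix}z&-b_{k-1}\\ b_k&0\end{pmatrix}\cdots\begin{pmatrix}z&-b_0\\ b_1&0\end{pmatrix}
=\begin{pmatrix}P_k&-b_0Q_k\\ b_kP_{k-1}&-b_0b_kQ_{k-1}\end{pmatrix}.
\]
Here $P_k(\theta,z)$ and $Q_k(\theta,z)$ are the determinants of $z-J_\theta$ restricted to $[1,k]$ and to $[2,k]$. They are $1$-periodic in $\theta$, and
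\begin{equation}\label{e.det}
Q_kP_{k-1}-P_kQ_{k-1}=\Pi_k^2,\qquad \Pi_k(\theta)=b_1\cdots b_{k-1}.
\end{equation}

Since $b_0(0)=0$, the half-line $[1,\infty)$ reduces $J_0$. Let $m$ be the spectral measure of $J_0$ at the site $1$, which is also the measure studied in \cite{QW}. It is supported in $\Sigma$. Its orthonormal polynomials are $\psi_k=P_{k-1}(0,\cdot)/\Pi_k(0)$, $k\ge1$. We use standard facts on orthogonal polynomials from \cite[Chapter III]{Sz}.

By the maximum principle, a polynomial $p$ of degree at most $k$ satisfies
\begin{equation}\label{e.BW}
|p(z)|\le e^{kL(z)}\max_\Sigma|p|.
\end{equation}
The function $L(x+iy)$ is even in $y$ and strictly increasing for $y>0$. For $y>0$, Harnack's inequality gives
\begin{equation}\label{e.Harnack}
L(x+iRy)\le RL(x+iy)\ \ (R\ge1),\qquad L(x'+iy)\le3L(x+iy)\ \ (|x'-x|\le y).
\end{equation}
For $E\in\Sigma$ we have $L(E+iy)=\frac12\int\log\big(1+y^2/(x-E)^2\big)\,dN(x)$. Hence, for $0<t<1$,
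\begin{equation}\label{e.NL}
N(I(E,y))\le3L(E+iy),\qquad N(I(E,ty))\log(1/t)\le L(E+iy).
\end{equation}

\subsection{Bounds for the Transfer Matrices}\label{ss.bounds}

Fix $E\in\Sigma$ and put
\[
\omega_k(x)=\sup_{y\in\R}\big(\log\|A_k(x+iy,E)\|-\pi k|y|\big),\qquad \varphi(k)=\omega_k(0).
\]
Informally, a reflection symmetry turns a large value of $\varphi(k)$ into a value twice as large at length $2k$. Repeating this would contradict $L(E)=0$. The idea is modelled on the chessboard estimates of statistical mechanics \cite{FILS}.

\begin{proposition}\label{p.bounds}
There is an absolute constant $C$ such that for all $n\ge1$:
\begin{itemize}
\item[(a)] both $\varphi(q_n)$ and $\big|\log|\Pi_{q_n}(0)/q_n|\big|$ are at most $C(1+h_n/a_{n+1})$;
\item[(b)] if $1\le k<q_n$, then $\varphi(k)\le C(h_1+\dots+h_n)$, and the terms $h_1,\dots,h_s$ may be omitted when $\|k\alpha\|\le\beta_s$;
\item[(c)] $\|A_k(\theta,E)\|\le e^{CS_n}$ for all real $\theta$ and all $k\le q_n$.
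\end{itemize}
\end{proposition}

\begin{proof}
Write $F(k)=\varphi(k)/k$. The entries of $A_k$ have exponential type at most $\pi k$ in $\theta$, so $\omega_k\le\log\sup_{\R}\|A_k\|$. By the uniform upper bound for cocycles over uniquely ergodic maps \cite{F},
\begin{equation}\label{e.limsup}
\limsup_{k\to\infty}F(k)\le L(E)=0.
\end{equation}

\emph{Step 1: reflection.} The functions $\omega_k$ are $1$-periodic and satisfy $\omega_{k+l}(x)\le\omega_k(x)+\omega_l(x+k\alpha)$. Since $A_1(-\theta-\alpha)=A_1(\theta)^T$, we have
\begin{equation}\label{e.sym}
A_k(-\theta-k\alpha)=A_k(\theta)^T.
\end{equation}
As $E$ is real, $A_k(iy-k\alpha)=A_k(iy)^*$ and $A_{2k}(iy-k\alpha)=A_k(iy)A_k(iy)^*$. Thus
\begin{equation}\label{e.reflect}
\omega_k(-k\alpha)=\varphi(k),\quad \omega_{2k}(-k\alpha)=2\varphi(k),\quad \omega_{k+l}(-k\alpha)\le\varphi(k)+\varphi(l).
\end{equation}
Next, if $x_1\le x\le x_2$ and $w=x_2-x_1>0$, then
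\begin{equation}\label{e.strip}
\omega_k(x)\le\max\{\omega_k(x_1),\omega_k(x_2)\}+\pi kw/2 .
\end{equation}
Indeed, for fixed $y_0$ the function $|y_0|+w/4+\big((y-y_0)^2+(x-x_1)(x_2-x)\big)/w$ is harmonic. It is at least $|y|$ in the strip, and at most $|y_0|+w/2$ when $y=y_0$. Subtract $\pi k$ times this function from $\log\|A_k\|$ and apply the maximum principle.

Let $\xi\equiv k\alpha\pmod1$. By \eqref{e.reflect} and \eqref{e.strip},
\begin{equation}\label{e.cross}
\omega_k(x)\le\varphi(k)+\pi k|\xi|/2\qquad\text{whenever } x(x+\xi)\le0 .
\end{equation}
Applied to $2k$, $2\xi$ and $x=-\xi$, this gives $F(k)\le F(2k)+\pi|\xi|$. By iteration,
\begin{equation}\label{e.double}
F(k)\le F(2^pk)+\pi2^p|\xi|\qquad(p\ge0).
\end{equation}

\emph{Step 2: an alternating expansion.} Let $k\ge1$ and $s\ge0$. Suppose that $x\equiv k\alpha\pmod 1$ has the sign of $\delta_s$ and that $|x|\le\beta_{s-1}$. We claim that
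\[
(k,x)=\sum_{l=s}^{s'}j_l(q_l,\delta_l),\qquad 1\le j_l\le a_{l+1}+1,
\]
where each tail $\sum_{i\ge l}j_i\delta_i$ has the sign of $\delta_l$.

Write $(k,x)=u(q_s,\delta_s)+v(q_{s-1},\delta_{s-1})$ with integers $u,v$, so that $|x|=u\beta_s-v\beta_{s-1}$. If $v<0$, then $u>0$ and $|x|>\beta_{s-1}$, which is excluded. If $v=0$, we are done. If $v>0$, put $j_s=u-\lfloor v\beta_{s-1}/\beta_s\rfloor\ge1$ and $(k',x')=(k,x)-j_s(q_s,\delta_s)$. Then $1\le k'<k$, the sign of $x'$ is that of $\delta_{s+1}$, and $|x'|<\beta_s$. Also $j_s\beta_s=|x|+|x'|<\beta_{s-1}+\beta_s$, so $j_s\le a_{s+1}+1$. The claim follows by induction on $k$.

Cut $A_k$ into pieces of lengths $j_{s'}q_{s'},\dots,j_sq_s$. Then \eqref{e.cross} applies to each piece, and $j_l\beta_l\le2/q_l$. Hence
\begin{equation}\label{e.zigzag}
\varphi(k)\le\sum_lj_lq_lG_l,\qquad G_l:=\frac{\pi}{q_l}+\max_{1\le j\le a_{l+1}+1}F(jq_l).
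\end{equation}
Here $\sum j_lq_l=k$ and $j_lq_l\le2q_{l+1}$. Every $k$ has such an expansion starting at $l=0$. If $\|k\alpha\|\le\beta_s$, it has one starting at $s$ or $s+1$.

\emph{Step 3: the bound on $G_i$.} Put $\gamma_i=\sum_{l\ge i}\rho^{\,i-l}h_{l+1}/q_{l+1}$. We have $h_{l+1}\le\max\{h_{i+1},a_{i+2},\dots,a_{l+1}\}$ for $l\ge i$. So the recursion for the $q_l$ gives $h_{l+1}/q_{l+1}\le C2^{(i-l)/2}h_{i+1}/q_{i+1}$. Therefore
\[
\frac1{2q_i}\le\frac{h_{i+1}}{q_{i+1}}\le\gamma_i\le C\frac{h_{i+1}}{q_{i+1}},\qquad \gamma_{i+1}\le\rho\gamma_i .
\]
Fix $\eta>0$. Let $K\ge0$ be the least number with $G_l\le\eta+K\gamma_l$ for all $l$. It is finite by \eqref{e.limsup}.

Let $T=2^t\ge4$ and $1\le j\le a_{i+1}+1$. Choose $p\ge0$ with $k=2^pjq_i\in[Tq_{i+1},2Tq_{i+1})$. Then $\|k\alpha\|\le2^pj\beta_i\le2T/q_i$, and \eqref{e.double} gives $F(jq_i)\le F(k)+2\pi T/q_i$. If $i\ge2t+5$, then $2T/q_i\le\beta_{i-2t-5}$. So in all cases \eqref{e.zigzag} bounds $F(k)$ by a convex combination of the $G_l$ with $l\ge i-2t-5$.

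For $l>i$ we have $\gamma_l\le\rho\gamma_i$. For $l\le i$ the weight of $G_l$ is at most $2q_{l+1}/(Tq_{i+1})$, and $q_{l+1}\gamma_l\le Ch_{l+1}\le C\rho^{\,l-i}q_{i+1}\gamma_i$. Since $\rho^{-2t}=T^{1/2}$, we obtain
\[
G_i\le\eta+\big(K(\rho+CT^{-1/2})+CT\big)\gamma_i .
\]
Fix $T$ with $\rho+CT^{-1/2}<1$. Then minimality of $K$ bounds it by an absolute constant. Letting $\eta\to0$ gives $G_i\le Ch_{i+1}/q_{i+1}$. This proves the first bound in (a) and, by \eqref{e.zigzag}, all of (b).

For (c), note that $\varphi(j)\le CS_n$ for $j\le q_n$. By \eqref{e.reflect}, $\omega_k(-j\alpha)\le CS_n$ for $0\le j\le k$. Let $l$ be maximal with $q_l\le k$. These points cut the circle into arcs of length at most $2/q_l$, and $k/q_l\le2S_n$. Now use \eqref{e.strip}.

\emph{Step 4: the sine product.} Write $p/q=p_n/q_n$. For $1\le k<q$ we have $\|k\alpha\|>1/(2q)$ and $|k\alpha-kp/q|<1/q$. So the segment from $kp/q$ to $k\alpha$ stays at distance at least $\|kp/q\|/4$ from $\Z$. Since $\prod_{0<k<q}|2\sin(\pi kp/q)|=q$, Taylor's formula and summation by parts give
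\[
\big|\log|\Pi_q(0)/q|\big|\le C+C\beta_n\max_{R<q}\Big|\sum_{k=1}^R\cot\pi k\alpha\Big|.
\]
Split $[1,R]$ greedily into at most $a_l$ runs of length $q_{l-1}$, for $l=n,\dots,1$. The runs with index at most $l$ have total length less than $q_l$.

The part of $\cot\pi x$ supported on $2^{-j-1}<\|x\|\le2^{-j}$ has mean zero and variation $O(2^j)$. By the Denjoy--Koksma inequality, each run contributes $O(2^j)$ to its sum. All the runs with $q_l\le2^j$ together also contribute $O(2^j)$, because their points are $2^{-j-1}$-separated. Summing over $2^j\le2q$ bounds the cotangent sum by $Cq+C\sum_{l\le n}a_lq_l\le Cqh_n$. As $q\beta_n\le1/a_{n+1}$, this completes (a).
\end{proof}

\subsection{Regular Levels}\label{ss.regular}

Fix $h_*\ge1$. In the rest of this section, the constants $c,C>0$ may depend on $h_*$, and $\asymp$ means comparable up to such constants. Call $n$ \emph{tame} if $n\ge10$ and $h_n\le h_*$. For a tame $n$ we write $q=q_n$ and
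\[
B_k=\begin{pmatrix}P_k&Q_k/q\\ P_{k-1}/q&Q_{k-1}/q^2\end{pmatrix}.
\]

\begin{lemma}\label{l.tame}
Let $n$ be tame and $k\in\{q_{n-1},q_n\}$.
\begin{itemize}
\item[(a)] For complex $\theta,z$ with $|\theta|\le2\beta_{n-1}$, we have $\|A_k\|+\|B_k\|\le Ce^{qL(z)}$. Also $|\det B_k(0,z)|\ge c$.
\item[(b)] There is $C_1=C_1(h_*)$ such that, for $E\in\Sigma$ and $y,T>0$, the bound $L(E+iy)\le T/q$ implies $L(E+ie^{-3T}y)\le C_1/q$.
\item[(c)] Every compact interval $I$ contains at least $cqN(I)-C$ zeros of $P_q(0,\cdot)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $z\in\Sigma$. For $l=n-3$ and $l=n-4$, Proposition \ref{p.bounds}(b) with $s=n-6$ and \eqref{e.reflect} give $\omega_k(-\delta_l)\le\varphi(q_l)+\varphi(k-q_l)\le C$. The strip between the two lines $\operatorname{Re}\theta=-\delta_l$ has width $O(1/q)$ and contains the disc $|\theta|\le2\beta_{n-1}$. By \eqref{e.strip}, $A_k$ is bounded on this disc.

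On the boundary circle $|b_0|,|b_k|\ge c/q$, so $B_k$ is bounded by the maximum principle. For general $z$ use \eqref{e.BW}. The determinant bound follows from \eqref{e.det} and Proposition \ref{p.bounds}(a).

(b) Let $\Delta$ be the interval with endpoints $\delta_{n-1}$ and $\delta_n$. If $\theta\in\Delta$, then $\theta+\delta_{n-1}$ or $\theta+\delta_n$ lies in $\Delta$. So every orbit starting in $\Delta$ splits into pieces of length $q_{n-1}$ or $q_n$ that start in $\Delta$. Hence
\[
L(z)\le q_{n-1}^{-1}\max_{k\in\{q_{n-1},q_n\}}\ \max_{\theta\in\Delta}\ \log^+\|A_k(\theta,z)\|.
\]
By (a) and \eqref{e.Harnack}, these norms are at most $C$ at $z=E$, and at most $Ce^{3T}$ for $|z-E|\le y$. By the Schwarz lemma they are at most $3C$ for $|z-E|\le e^{-3T}y$.

(c) We may assume that the endpoints of $I$ lie in $\Sigma$. Let $E$ be one of them. By (a), one of $P_k(\cdot,E)$ and $Q_k(\cdot,E)/q$ has modulus at least $c$ at $\theta=0$. By Jensen's formula, it has at most $C$ zeros in $\Delta$, counted with multiplicity. So for the corresponding restriction of $J_\theta$, the number of eigenvalues below $E$ varies by at most $C$ over $\theta\in\Delta$. The counts for $[1,k]$ and $[2,k]$ differ by at most one. Therefore the number $Z_k(\theta)$ of zeros of $P_k(\theta,\cdot)$ in $I$ is at most $Z_k(0)+C$ on $\Delta$.

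Now cut $J_0$ into the pieces used in (b). Each cut has rank two, so $N(I)\le(\max_kZ_k(0)+C)/q_{n-1}$. Finally $Z_{q_n}(0)\ge Z_{q_{n-1}}(0)-1$, because between two zeros of an orthogonal polynomial there is a zero of each later one.
\end{proof}

Let $\nu$ be a large integer, fixed in the next proof. Call $n$ \emph{regular} if $n$ and $n-\nu$ are tame. For regular $n$ and $E\in\Sigma$, define $r_n(E)>0$ and $I_n(E)$ by
\[
L(E+ir_n(E))=s_n:=24C_1/q_{n-\nu},\qquad I_n(E)=I(E,r_n(E)).
\]

\begin{proposition}\label{p.local}
For a suitable $\nu=\nu(h_*)$ the following holds. Let $n$ be regular, $E\in\Sigma$, $r=r_n(E)$ and $I=I_n(E)$. Then:
\begin{itemize}
\item[(a)] $\|B_q(\theta,z)\|\le C$ for $|\theta|\le1/q$ and $|z-E|\le3r$;
\item[(b)] $N(I)\asymp1/q$ and $m(I)\asymp qr$;
\item[(c)] $P_q(0,\cdot)$ takes on $I$ a value at least $c$ and a value at most $-c$.
\end{itemize}
\end{proposition}

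\begin{proof}
Let $y=r/12$ and $\sigma=L(E+iy)$, so that $s_n/12\le\sigma\le s_n$. Lemma \ref{l.tame}(b) at level $n-\nu$ gives $L(E+ity)\le\sigma/2$ with $t=e^{-72C_1}$. By \eqref{e.Harnack} and \eqref{e.NL}, $N(I(E,u))\le3\sigma u/y$ for $u\ge y$. Hence
\begin{align*}
\frac\sigma2\le L(E+iy)-L(E+ity)&\le N(I)\log\frac1t+\frac12\int_{\R\setminus I}\frac{y^2\,dN(x)}{(x-E)^2}\\
&\le N(I)\log\frac1t+\frac\sigma4 .
\end{align*}
So $cs_n\le N(I)\le3s_n$, with $c$ independent of $\nu$. By Lemma \ref{l.tame}(c), we can fix $\nu$ so that $P_q(0,\cdot)$ has three consecutive zeros $x_1<x_2<x_3$ in $I$. With $\nu$ fixed, $s_n\asymp1/q$. This gives $N(I)\asymp1/q$, and (a) follows from Lemma \ref{l.tame}(a) and \eqref{e.Harnack}.

From now on $\theta=0$. By Cauchy's estimate, $\|\partial_zB_q\|\le C/r$ on $I$. The polynomial $Q_q$ has a zero in $(x_1,x_2)$ and one in $(x_2,x_3)$. At these zeros $P_q$ has opposite signs, and $|P_q|=\Pi_q^2/|Q_{q-1}|\ge c$. This is (c).

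The Gauss quadrature weight of $m$ at a zero $x$ of $P_k$ is $Q_k(x)/P_k'(x)$. The Chebyshev--Markov--Stieltjes inequalities and \eqref{e.det} give
\[
m(I)\ge\frac{Q_q(x_2)}{P_q'(x_2)}=\frac{\Pi_q^2}{P_{q-1}(x_2)P_q'(x_2)}\ge cqr .
\]
For $k=q$ or $k=q-1$, let $x\in I$ be a zero of $P_k$. The quadrature is exact in degree $2k-2$, so
\[
\int_IP_k^2\,dm\le4r^2\int\frac{P_k(u)^2}{(u-x)^2}\,dm(u)=4r^2Q_k(x)P_k'(x).
\]
Thus $\int_I(P_q^2+P_{q-1}^2/q^2)\,dm\le Cqr$. The integrand is at least $c$, since $B_q$ is bounded and $|\det B_q|\ge c$. Hence $m(I)\le Cqr$.
\end{proof}

\subsection{Fast and Slow Moves}\label{ss.moves}

A large partial quotient creates a barrier near $\theta=0$. It is the source of the slow moves.

\begin{lemma}\label{l.barrier}
For every $t>0$ there are $\eta,c_t>0$ with the following property. Let $n$ be regular,  $j=\lfloor\eta a_{n+1}\rfloor\ge1$ and $E\in\Sigma$. If $E'\in\Sigma\cap I_n(E)$ and $|P_q(0,E')|\ge t$, then
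\[
\sum_{i=1}^{q_{n+1}}\psi_i(E')^2\ge4^j\max\Big\{1,\frac{c_t}{q\,r_n(E)}\Big\}.
\]
\end{lemma}

\begin{proof}
We take $\eta$ small. For $0\le i\le j$ we have $q|i\delta_n|\le\eta$, and also $q\beta_n\le\eta$. By Proposition \ref{p.local}(a) and the Schwarz lemma,
\[
A_q(iq\alpha,E')=\operatorname{diag}(P_q(0,E'),0)+O(\eta).
\]
The first column of $A_{iq}(0,E')$ is $(P_{iq},b_{iq}P_{iq-1})$. By induction on $i\le j$,
\[
|b_{iq}P_{iq-1}|\le|P_{iq}|\qquad\text{and}\qquad |P_{(i+1)q}|\ge\tfrac t2|P_{iq}| .
\]
Moreover $|\Pi_q(i\delta_n)|\asymp q$, by \eqref{e.det} and the Schwarz lemma. So $|b_{iq+1}\cdots b_{(i+1)q}|\le C\eta\le t/4$ at $\theta=0$. With $k=jq$, we conclude that at $E'$
\begin{equation}\label{e.growth}
|\psi_{k+1}|\ge2^j,\quad |b_k\psi_k|\le\frac{C\eta}q|\psi_{k+1}|,\quad |b_{k+q}\psi_{k+q+1}|\ge\frac{ct}q|\psi_{k+1}| .
\end{equation}
Since $k+q\le q_{n+1}$, this gives the lower bound $4^j$.

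Let $r=r_n(E)$. By Proposition \ref{p.local}(a),(c), the polynomial $P_q(j\delta_n,\cdot)$ has a zero $x\in I_n(E)$. Let $(u_1,\dots,u_q)$, with $u_1=1$, be the corresponding eigenvector of $J_0$ restricted to $[k+1,k+q]$. Evaluating \eqref{e.det} and the Christoffel--Darboux formula at $(j\delta_n,x)$ gives
\[
|u_q|=|P_{q-1}/\Pi_q|=|\Pi_q/Q_q|\ge c,\qquad \|u\|^2=P_q'P_{q-1}/\Pi_q^2\le C/(qr).
\]
Green's identity reads
\[
(E'-x)\sum_{i=1}^q\psi_{k+i}u_i=b_k\psi_k+b_{k+q}\psi_{k+q+1}u_q .
\]
By \eqref{e.growth}, the right side has modulus at least $ct2^j/q$. As $|E'-x|\le2r$, the Cauchy--Schwarz inequality gives $\sum_{i=1}^q\psi_{k+i}^2\ge ct^24^j/(qr)$.
\end{proof}

\begin{proposition}\label{p.moves}
There are $\kappa\in(0,1)$ and $\nu_1>\nu$, depending only on $h_*$, such that the following holds. Let $n$ and $n'\ge n+\nu_1$ be regular, $q=q_n$, $q'=q_{n'}$ and $E\in\Sigma$. For $E'\in\Sigma\cap I_n(E)$ put $\mathcal T(E')=\log(r_n(E)/r_{n'}(E'))$. Then:
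\begin{itemize}
\item[(1)] $\log(10/\kappa)\le\mathcal T(E')\le Cq'/q$ for every $E'$;
\item[(2)] $\mathcal T(E')\le2\log(q'/q)+C$ for some $E'$;
\item[(3)] $\mathcal T(E')\ge ca_{n+1}-C$ for some $E'$;
\item[(4)] $|E'-E|\ge\kappa r_n(E)$ for some $E'$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $r=r_n(E)$ and $I=I_n(E)$. For $E'\in\Sigma\cap I$ and $0<u<1$, \eqref{e.Harnack} and \eqref{e.NL} give
\begin{equation}\label{e.small}
s_n/3\le L(E'+ir)\le3s_n,\qquad N(I(E',ur))\le CN(I)/\log(1/u).
\end{equation}
The second bound with $E'=E$ proves (4) for small $\kappa$.

(1) Choose $\nu_1$ so that $3s_{n'}/s_n\le\kappa/10$. By \eqref{e.small} and \eqref{e.Harnack}, $r_{n'}(E')\le3rs_{n'}/s_n$, which is the lower bound. The upper bound is Lemma \ref{l.tame}(b) at level $n'$, with $T=3s_nq'$.

(2) Cover $\Sigma\cap I$ by finitely many intervals $I_{n'}(E')$ so that no point lies in more than two of them. Each has $N$-measure at least $c/q'$ and lies in $I(E,2r)$, which has $N$-measure at most $C/q$. So there are at most $Cq'/q$ of them. By Proposition \ref{p.local}(b), one of them satisfies $Cq'r_{n'}(E')\ge m(I_{n'}(E'))\ge cqr\cdot q/q'$.

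(3) The functions $\zeta\mapsto P_q(0,E+r\zeta)$ form a normal family on $|\zeta|<3$. By Proposition \ref{p.local}(c), no limit vanishes identically. So each has at most $C$ zeros in $|\zeta|\le2$, and has modulus at least $t(u)>0$ on $[-1,1]$ outside the $u$-neighborhood of these zeros. Taking $u$ small in \eqref{e.small}, we find $E'\in\Sigma\cap I$ with $|P_q(0,E')|\ge t$, where $t=t(h_*)$.

The Christoffel--Darboux formula and Proposition \ref{p.local}(a) at level $n'$ give
\[
\sum_{i=1}^{q'}\psi_i(E')^2=\frac{P_{q'}'P_{q'-1}-P_{q'}P_{q'-1}'}{\Pi_{q'}^2}\le\frac C{q'r_{n'}(E')} .
\]
Comparison with Lemma \ref{l.barrier} proves (3) when $a_{n+1}\ge1/\eta$. For smaller $a_{n+1}$ it follows from (1).
\end{proof}

\subsection{The Spectrum near a Gap}\label{ss.edges}

\begin{lemma}\label{l.edge}
Let $E$ be an endpoint of a gap of $\Sigma$. Then $\liminf|P_{q_n}(0,E)|>0$ along any sequence of regular levels with $a_{n+1}\to\infty$.
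\end{lemma}

\begin{proof}
Suppose that $P_q(0,E)\to0$ along such a sequence. The matrices
\[
M(\theta,z)=\begin{pmatrix}P_q&-qb_0^2Q_q\\ P_{q-1}/q&-b_0^2Q_{q-1}\end{pmatrix}
\]
are diagonally conjugate to the transfer matrices of $P_{k+1}=zP_k-b_k^2P_{k-1}$. So $P_{6q}(\theta,z)$ is the upper left entry of $M(\theta+5\delta_n,z)\cdots M(\theta,z)$.

By Proposition \ref{p.local}(a), we may assume that $M(x/q,E+r_n(E)\zeta)$ converges to $\mathcal M(x,\zeta)$ locally uniformly on $|x|<1$, $|\zeta|<3$. Since $q\delta_n\to0$, the rescaled $P_{6q}$ converges to $(\mathcal M^6)_{11}$. The limit has these properties:
\begin{itemize}
\item $\mathcal M_{22}=O(x^2)$, and $\det\mathcal M=D(x)^2$ with $D(x)\asymp x$ for small $x>0$;
\item $\mathcal M_{11}$ is even in $x$ by \eqref{e.sym} and vanishes at $(0,0)$, so $\mathcal M_{11}(x,0)=O(x^2)$;
\item $\mathcal M_{11}(0,\cdot)\not\equiv0$, by Proposition \ref{p.local}(c).
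\end{itemize}
Choose $\zeta_1\in(-1,1)$ on the side of the gap with $\mathcal M_{11}(0,\zeta_1)\ne0$, and then fix a small $x>0$. As $\zeta$ runs from $0$ to $\zeta_1$, the quantity $w=\operatorname{tr}\mathcal M/(2D)$ starts at $O(x)$ and leaves $[-1,1]$. In terms of the Chebyshev polynomials of the second kind,
\[
(\mathcal M^6)_{11}=D^6\big(U_6(w)-(\mathcal M_{22}/D)U_5(w)\big),\qquad \mathcal M_{22}/D=O(x).
\]
The polynomial $U_6$ changes sign three times in each of $(0,1)$ and $(-1,0)$. As $r_n(E)\to0$, it follows that $P_{6q}(x/q,\cdot)$ has three zeros inside the gap for large $n$.

Take a bounded subinterval $(e-\ell,e+\ell)$ of the gap that contains these zeros. Some nonzero combination $u$ of the three eigenvectors vanishes at the sites $1$ and $6q$. Extended by zero, it satisfies $\|(J_{x/q}-e)u\|<\ell\|u\|$. This is impossible, since $\operatorname{dist}(e,\Sigma)\ge\ell$.
\end{proof}

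\begin{proposition}\label{p.gaps}
Suppose that $a_{n+1}/S_n\to\infty$ and $a_{n+2}\to\infty$ along a sequence of regular levels. Then, for every $d\ge1$, every endpoint of a gap of $d\Sigma$ is a limit of other gaps.
\end{proposition}

\begin{proof}
Work along the given sequence, and write $a=a_{n+1}$ and $q'=q_{n+1}$. Since $q\le e^{S_n}$, we have $q'=e^{o(a)}$. By Proposition \ref{p.bounds}(a),
\begin{equation}\label{e.oa}
|\Pi_{q'}(0)|=e^{o(a)},\qquad \max_\Sigma|P_{q'}(0,\cdot)|\le e^{o(a)} .
\end{equation}
Call the zeros of $P_{q'}(0,\cdot)$ \emph{nodes}. Let $\mathcal E$ be a finite set of endpoints of gaps of $\Sigma$, and let $E\in\mathcal E$.

Let $\Theta=e^{CS_n}$ be the bound in Proposition \ref{p.bounds}(c), and put $y_0=1/(q\Theta)=e^{-o(a)}$. Expanding the product in powers of $z-E$ gives
\begin{equation}\label{e.perturb}
\|A_k(\theta,z)\|\le\Theta e^{k\Theta|z-E|}\le3\Theta\qquad(k\le q,\ \theta\in\R,\ |z-E|\le y_0).
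\end{equation}
By Lemma \ref{l.edge}, there is $t>0$ with $|P_q(0,E)|\ge2t$ for all $E\in\mathcal E$ and large $n$. Take $\eta=\eta(t)$ from Lemma \ref{l.barrier} and put $y_1=2^{-\eta a/4}$. By \eqref{e.perturb} and the Schwarz lemma, $|P_q(0,\cdot)|\ge t$ on $I(E,y_1)$ for large $n$.

Let $E'\in\Sigma\cap I(E,y_1)$. By Lemma \ref{l.barrier}, applied with center $E'$, the vector $(\psi_i(E'))_{i\le q'}$ has norm at least $2^{\eta a-1}$. The restriction of $J_0-E'$ to $[1,q']$ maps it to a vector of norm $|P_{q'}/\Pi_{q'}|\le e^{o(a)}$. Hence $E'$ lies within $y_1^3$ of a node.

Next we count nodes. The ratio $\Pi_{q'}/P_{q'}$ is an entry of the resolvent of a symmetric matrix, so $|P_{q'}(0,E+iy_1)|\ge y_1|\Pi_{q'}(0)|=e^{-O(a)}$ by \eqref{e.oa}. By \eqref{e.perturb}, $|P_{q'}(0,E+iy_0)|\le(3\Theta)^{a+1}=e^{o(a^2)}$. From $E+iy_1$ to $E+iy_0$ the distance to every node increases, and the distance to a node in $I(E,y_1)$ grows by a factor of at least $y_0/(2y_1)$. So $I(E,y_1)$ contains $o(a)$ nodes.

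The interval $[y_1^2,y_1]$ contains on the order of $a$ disjoint intervals $[\xi/2,2(d+1)\xi]$. One of them therefore contains no distance from a point of $\mathcal E$ to a node. We obtain arbitrarily small $\xi>0$ such that
\begin{equation}\label{e.annulus}
|x-E|\notin(\xi,(d+1)\xi)\qquad\text{for all }x\in\Sigma,\ E\in\mathcal E .
\end{equation}

Now let $e\in d\Sigma$ and $(e,e+\ell)\cap d\Sigma=\emptyset$; the other side is symmetric. If $e=E_1+\dots+E_d$ with $E_j\in\Sigma$, then each $E_j$ lies in the finite set
\[
\mathcal E=\{E\in\Sigma:(E,E+\ell)\cap\Sigma=\emptyset\}.
\]
By compactness, every $(x_1,\dots,x_d)\in\Sigma^d$ whose sum is close to $e$ is close to such a representation. Then $x_j\le E_j$ for all $j$. If $e-\sum x_j<(d+1)\xi$, then \eqref{e.annulus} forces $E_j-x_j\le\xi$ for all $j$. Thus $d\Sigma$ misses $(e-(d+1)\xi,e-d\xi)$ for arbitrarily small $\xi$. Since $d\Sigma$ has no isolated points, infinitely many gaps accumulate at $e$.
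\end{proof}

\section{Sums of Steerable Sets}\label{s.steer}

In this section we prove Theorem \ref{t.steer}. Think of $-\log\varepsilon_i(E)$ as time. Each summand follows a prescribed schedule, and at favorable moments it offers a choice between two continuations. The schedules are arranged so that many choices are offered in every time window of a fixed length.

\begin{theorem}[Basu and Sly, {\cite[Theorem 1]{BS}}]\label{t.BS}
There is $M_0$ with the following property. Let $(X_i)_{i\in\Z}$ and $(Y_i)_{i\in\Z}$ be independent sequences of independent fair bits. Then almost surely there is $\phi:\Z\to\Z$ such that $1\le\phi(i+1)-\phi(i)\le M_0$ and $X_i=Y_{\phi(i)}$ for all $i$.
\end{theorem}

Put $M=4M_0$. We enlarge the probability space whenever a coupling requires it.

\subsection{Free Blocks}

Divide the steps into blocks $[\Lambda k,\Lambda(k+1))$. For one data sequence, let $\hat f_k$ and $\hat g_k$ be the sums of the $f_i$ and of the $g_i$ over block $k$. Choose $\mu,v>0$ with $\mathbb Ee^{\mu f}\le e^{\mu v-1}$, and put $V=v\Lambda$. Then $\mathbb P(\hat f_k\ge uV)\le e^{-u\Lambda}$ for $u\ge1$.

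Call block $k$ \emph{nice} if $\hat f_k\le V$ and $\hat g_k\ge8MV$. Since $\mathbb Eg=\infty$, the probability of this tends to $1$ as $\Lambda\to\infty$. The \emph{load} of a block is $0$ if it is nice, and $2+\lfloor\hat f_k/V\rfloor$ otherwise. Fix $\Lambda$ so large that, for all $j\ge1$, the load is at least $j$ with probability at most $8^{-j}$. The loads are then bounded above by i.i.d.\ variables $W_k$ with $\mathbb P(W_k\ge j)=8^{-j}$.

Put $R_{-1}=0$ and $R_k=\max\{R_{k-1}-1,0\}+W_k$. Call block $k$ \emph{free} if $R_k=0$. In that case $W_l+\dots+W_k\le k-l$ for all $l\le k$. So a free block $k$ is nice, and for every $l\le k$,
\begin{equation}\label{e.free}
\sum_{l\le j<k}\hat f_j\le2V(k-l),\qquad \sum_{l\le j<k,\ j\text{ nice}}\hat g_j\ge4MV(k-l).
\end{equation}

The free blocks form a renewal process. Its waiting time is the first $n$ with $W_1+\dots+W_n=n-1$. The sequences $(W_1,\dots,W_n)$ for which this happens first at $n$ encode plane trees with $n$ vertices. So the waiting time equals $n$ with probability
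\[
\frac1n\binom{2n-2}{n-1}\Big(\frac18\Big)^{n-1}\Big(\frac78\Big)^n .
\]
Each of these numbers is at most half the previous one. Thus, given which earlier blocks are free, the next block is free with probability at least $1/2$. Consequently the set of free blocks contains a random set $\Gamma$ that includes each $k\ge0$ independently with probability $1/2$.

\subsection{Schedules}

A \emph{schedule} is a function $\tau$ with
\[
3V(k-l)\le\tau(k)-\tau(l)\le3MV(k-l)\qquad(k\ge l).
\]

\begin{lemma}\label{l.schedule}
Let $\Gamma_1,\dots,\Gamma_4$ be copies of $\Gamma$, either all equal or independent. Almost surely there are schedules $\tau_1,\dots,\tau_4$ such that $\bigcup_j\tau_j(\Gamma_j)$ contains all large multiples of $3MV$.
\end{lemma}

\begin{proof}
After division by $3MV$, we need maps with slopes in $[1/M,1]$ such that the images contain all large integers.

First let $\Gamma',\Gamma''$ be independent copies of $\Gamma$. Let $X$ be the indicator of $\Gamma'$ and $Y$ the indicator of the complement of $\Gamma''$. Extend both to negative indices by independent fair bits. Let $\Phi$ be the piecewise linear inverse of the map $\phi$ from Theorem \ref{t.BS}; its slopes lie in $[1/M_0,1]$. If a large integer $i$ is not in $\Gamma'$, then $Y_{\phi(i)}=0$, so $i\in\Phi(\Gamma'')$. This settles the independent case.

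Now let all $\Gamma_j$ equal $\Gamma$. Put $\mathcal X=\bigcup_{j\ge0}[4^j,2\cdot4^j)$ and $\mathcal Y=\bigcup_{j\ge0}[2\cdot4^j,4^{j+1})$. The maps $x\mapsto|\mathcal X\cap[0,x)|$ and $x\mapsto|\mathcal Y\cap[0,x)|$ send $\Gamma\cap\mathcal X$ and $\Gamma\cap\mathcal Y$ to independent copies $\Gamma',\Gamma''$ of $\Gamma$.

Restrict the first map to the intervals with $j$ even, or with $j$ odd, and interpolate linearly. This gives maps $\sigma_1,\sigma_2$ with slopes $1$ and $2/7$ such that $\Gamma'\subset\sigma_1(\Gamma)\cup\sigma_2(\Gamma)$. The second map gives $\sigma_3,\sigma_4$ for $\Gamma''$ in the same way. The required maps are $\sigma_1$, $\sigma_2$, $\Phi\circ\sigma_3$ and $\Phi\circ\sigma_4$.
\end{proof}

Now fix a steerable set, and consider only blocks late enough for (S1)--(S4) to hold. If a chain of moves is at $E$ at the beginning of block $k$, its \emph{time} is $t_k=-\log\varepsilon_{\Lambda k}(E)$. Its \emph{error} for a schedule $\tau$ is $e_k=t_k-\tau(k)$. By (S1), any passage through a nice block takes time at most $\Lambda e^V$. Put $D=\Lambda e^V+3MV$.

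\begin{lemma}\label{l.follow}
Let $k>l$ and let block $k$ be free. From any point at the beginning of block $l$, there is a chain of moves to the beginning of block $k$ with
\[
|e_k|\le\max\{D,\ |e_l|-V(k-l)\}.
\]
\end{lemma}

\begin{proof}
At the beginning of block $j$, let $x_j=\tau(k)-t_j-\sum_{j\le i<k}\hat f_i$. If the block is nice and $x_j>0$, use (S3) throughout it. Otherwise use (S2) throughout it.

In the first case $x_{j+1}\ge-D$, and in the second $x_{j+1}\ge x_j$. By \eqref{e.free}, $x_l\ge V(k-l)-e_l$. Hence $e_k=-x_k\le\max\{D,e_l-V(k-l)\}$.

For the lower bound, suppose first that $x_j>0$ for all $l\le j<k$. Then \eqref{e.free} gives $t_k\ge t_l+4MV(k-l)$, so $e_k\ge e_l+V(k-l)$. Otherwise let $j<k$ be the last index with $x_j\le0$. By \eqref{e.free}, $\tau(k)\le t_j+2V(k-j)$ and $t_k\ge t_j+4MV(k-j-1)$. So $e_k\ge-2V\ge-D$.
\end{proof}

\subsection{Filling an Interval}

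The last step adapts Kakeya's greedy argument for the subsums of a series.

\begin{proof}[Proof of Theorem \ref{t.steer}]
Put
\[
G=2+\lceil D/V\rceil,\quad \Delta=3MV(2G+2),\quad Z=\lceil3e^{2D+\Delta}/\kappa\rceil,\quad d_0=4Z .
\]
Fix points $E_j\in K_j$ and $\eta>0$. We find an interval in $K_1+\dots+K_d$ within $2d\eta$ of $\sum E_j$. The summands with $j>d_0$ stay at $E_j$, so we may assume that $d=d_0$.

Divide the summands into $Z$ teams of four, and give each team the schedules of Lemma \ref{l.schedule}. For each summand select a maximal $G$-separated set of free blocks. Call these blocks \emph{forks}, and call $\tau_j(k)$ the \emph{date} of the fork $k$ of summand $j$. For all large $t$, each team has a fork with date in $(t,t+\Delta]$.

By (S1), $\varepsilon_i(E_j)\to0$. Start each summand at $E_j$, at the beginning of a block so late that its radius is less than $\eta$. By (S1), every infinite chain of moves converges to a point of $K_j$ within $2\eta$ of $E_j$. Discard all forks with date less than $t_*$, where $t_*$ is large. By Lemma \ref{l.follow}, each summand can reach its first fork with error at most $D$.

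Suppose that a summand is at the beginning of a fork, at a point $E$ with radius $\varepsilon$ and with error at most $D$. It either stays at $E$ or makes a move as in (S4). In both cases it finishes the block in some fixed way, with error at most $2D$. It then uses Lemma \ref{l.follow} to reach its next fork with error at most $D$. This defines an infinite binary tree of chains.

After the first move in the fork, the chain travels at most $\sum_{i\ge1}(\kappa/10)^i\varepsilon\le\kappa\varepsilon/9$. Define the \emph{value} of a vertex of the tree as the expected limit point when all later choices are made by fair coins. The values of its two children then differ from its own value by $\pm\xi$, where $\kappa\varepsilon/3\le\xi\le\varepsilon$. Along every branch the values converge to the limit point.

List the forks of all summands by date, $\tau^{(1)}\le\tau^{(2)}\le\cdots$. Whatever choices were made earlier, the increment $\xi_p$ at the $p$-th fork satisfies
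\[
u_p:=\tfrac\kappa3e^{-D-\tau^{(p)}}\le\xi_p\le e^{D-\tau^{(p)}} .
\]
Put $U_p=\sum_{i>p}u_i$; these sums are finite and tend to $0$. At least $Z$ forks have dates in $(\tau^{(p)},\tau^{(p)}+\Delta]$, so $\xi_p\le U_p$ by the choice of $Z$.

Let $v_p$ be the sum of the values of all summands after $p$ forks, and let $|x-v_0|\le U_0$. At each fork choose the child that moves this sum in the direction of $x$. By induction,
\[
|x-v_p|=\big||x-v_{p-1}|-\xi_p\big|\le\max\{U_{p-1}-u_p,\ \xi_p\}=U_p .
\]
So the limit points add up to $x$. Thus $[v_0-U_0,v_0+U_0]$ is the required interval.
\end{proof}

\section{Concluding the Proofs}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.vector}]
Under Lebesgue measure, the conditional probability of $a_n\ge k$ given $a_1,\dots,a_{n-1}$ is $(1+s)/(k+s)$, where $s=q_{n-2}/q_{n-1}$. It lies between $1/k$ and $2/k$. So we can generate $\alpha$ from i.i.d.\ variables $w_n\ge1$ such that
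\[
\mathbb P(w_n>x)=1/x\quad(x\ge1),\qquad w_n/2\le a_n\le2w_n .
\]

\emph{Regular levels.} Take $h_*=2\cdot10^4$, and take $\nu,\nu_1,\kappa$ from Section \ref{s.local}. Put $n_0=0$. Given $n_i$, let $z_l=\max_{n_i<j\le l}\rho^{\,l-j}w_j$, and let $n_{i+1}$ be the first $n\ge n_i+\nu_1$ with $z_{n-\nu}\le10^4$ and $z_n\le10^4$. By induction $h_{n_i-\nu},h_{n_i}\le h_*$, so $n_i$ is regular for large $i$.

The Markov chain $z_{l+1}=\max\{\rho z_l,w_{l+1}\}$ satisfies
\[
\mathbb E(\sqrt{z_{l+1}}\mid z_l)\le\sqrt{\rho z_l}+2 ,
\]
and the right side is at most $0.95\sqrt{z_l}$ when $z_l>10^4$. So its return times to $[0,10^4]$ have exponential tails. After each return, the next $\nu_1$ values of $w$ are all at most $2$ with probability $2^{-\nu_1}$, and then the stopping rule is met. Hence $n_{i+1}-n_i$ has exponential tails. The strings $(w_j)_{n_i<j\le n_{i+1}}$ are i.i.d.

\emph{Intervals.} With suitable absolute constants, put
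\[
f_i=C+2\sum_{n_i<j\le n_{i+1}}\log(3w_j),\qquad g_i=\max\{0,\ cw_{n_i+1}-C\}.
\]
These pairs are i.i.d., and $\mathbb Eg_i=\infty$. Both $\log w_j$ and $n_{i+1}-n_i$ have exponential tails, so $f_i$ has a finite exponential moment. Since $q_j\le3w_jq_{j-1}$, Proposition \ref{p.moves} shows that $\Sigma_\alpha$ is $\kappa$-steerable with these data and $\varepsilon_i=r_{n_i}$.

The independent case of Theorem \ref{t.steer} now gives Theorem \ref{t.vector}. The equal case shows that, almost surely, $d\Sigma_\alpha$ is the closure of its interior for all $d\ge d_0$.

\emph{Gaps.} It remains to check the hypothesis of Proposition \ref{p.gaps}. Truncating $w_1,\dots,w_n$ at $n^2$ shows that $S_n/(n\log n)$ is bounded in probability. Since $n_i/i$ converges, the same holds for $S_{n_i}/(i\log i)$. It follows that $\sum_i1/S_{n_i}=\infty$ almost surely. Otherwise this sum would be bounded on an event of positive probability, while its integral over that event is at least a positive multiple of $\sum_{i\ge2}1/(i\log i)$.

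For a fixed integer $K\ge1$, consider the event that $w_{n_i+1}\ge2KS_{n_i}$ and $w_{n_i+2}\ge2K$. It is determined by time $n_{i+1}$, and its conditional probability at time $n_i$ is $1/(4K^2S_{n_i})$. By the conditional Borel--Cantelli lemma, it almost surely occurs infinitely often. Letting $K\to\infty$ gives regular levels with $a_{n+1}/S_n\to\infty$ and $a_{n+2}\to\infty$. So $d\Sigma_\alpha$ is a Cantorval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.bounded}]
Take $h_*=\sup_na_n$, so that all large levels are regular. Apply Proposition \ref{p.moves} to the levels $i\nu_1$. By (1) with $E'=E$, the ratios of consecutive radii $r_{i\nu_1}(E)$ are bounded, and the radii tend to zero. Each $r_n$ is bounded below on $\Sigma$, because $L(E+iy)\to0$ uniformly on $\Sigma$ as $y\downarrow0$, by Dini's theorem. By (4), there is therefore $c>0$ such that for every $E\in\Sigma$ and $0<y\le\operatorname{diam}\Sigma$, some $E'\in\Sigma$ satisfies $cy\le|E'-E|<y$.

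Let $E$ be an endpoint of a bounded gap of length $y$. No gap of length at least $y$ separates $E$ from $E'$, so the bridge at $E$ has length at least $cy$. Thus $\Sigma$ has thickness at least $c$. By the theorem of Astels \cite[Theorem 2.4]{A}, the sum of $d$ copies of a Cantor set of thickness $\tau$ is an interval when $d\tau/(1+\tau)\ge1$.
\end{proof}

\end{document}
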